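\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ass}[2]{\vskip0.3cm\noindent{\bf #1}. {\sl #2}\vskip0.3cm\noindent}

\begin{document}

\title{Representations of $SO(2n+1)$ over an arbitrary non-archimedean local field: endoscopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

Let $F$ be a non-archimedean local field of residual characteristic $p$. We assume nothing about $p$ or about the characteristic of $F$. For $n\geq1$, let $G_{iso}$ be the split group $SO(2n+1)$ over $F$ and $G_{an}$ its non-split inner form. Put $sgn_{iso}=1$ and $sgn_{an}=-1$. Let $Irr_t$ be the disjoint union of the sets of irreducible tempered representations of $G_{iso}(F)$ and $G_{an}(F)$.

By a parameter we mean a continuous homomorphism $\varphi:W_F\times SL(2;{\mathbb C})\to Sp(2n;{\mathbb C})$ which is bounded on $W_F$ and algebraic on $SL(2;{\mathbb C})$. Let $Z(\varphi)$ be its centralizer, ${\bf Z}(\varphi)$ the component group of $Z(\varphi)$, and $\tau_\varphi$ the representation of $GL(2n;F)$ attached to $\varphi$. Suppose that a representation $\pi(\varphi,\epsilon)\in Irr_t$ is given for each character $\epsilon$ of ${\bf Z}(\varphi)$. For $h\in Z(\varphi)$ with $h^2=1$, put
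$$\Pi(\varphi,h)=\sum_\epsilon\epsilon(h)\pi(\varphi,\epsilon)=\Pi_{iso}(\varphi,h)+\Pi_{an}(\varphi,h),$$
where the last two terms are the parts living on the two groups. The eigenspaces of $h$ for $1$ and $-1$ give a decomposition $\varphi=\varphi_1\oplus\varphi_2$, in dimensions $2n_1$ and $2n_2$.

When $\varphi$ is unramified, Lusztig \cite{L} constructed representations $\pi^{Lu}(\varphi,\epsilon)$. Waldspurger \cite{W5} proved that they satisfy the endoscopic identities if $F$ has characteristic $0$ and $p>6n+4$. We remove the restrictions on $p$, on the characteristic and on the ramification of $\varphi$.

\ass{Theorem 1}{There is a unique family, indexed by $n$, of bijections $(\varphi,\epsilon)\mapsto\pi(\varphi,\epsilon)$ from conjugacy classes of pairs onto $Irr_t$, such that $\pi(\varphi,\epsilon)$ lives on $G_\sharp(F)$ with $sgn_\sharp=\epsilon(-1)$ and:

(i) the character of $\Pi_{iso}(\varphi,1)$ is stable, and transfers to the twisted character of an extension of $\tau_\varphi$;

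(ii) for $\sharp=iso$ or $an$, the character of $\Pi_{iso}(\varphi_1,1)\otimes\Pi_{iso}(\varphi_2,1)$ transfers to that of $sgn_\sharp\Pi_\sharp(\varphi,h)$.

Moreover, $\pi(\varphi,\epsilon)=\pi^{Lu}(\varphi,\epsilon)$ for every unramified $\varphi$.}

Properties (i) and (ii) are identities between functions on regular elements. They are written out in 1.2. In small positive characteristic it was not known that such a function determines a representation. So we also prove the following theorem.

\ass{Theorem 2}{Let $H^+$ be a smooth linear algebraic group over $F$ whose identity component is reductive. The character of every smooth complex representation of finite length of $H^+(F)$ is a locally integrable function.}

In characteristic $0$, the bijection of theorem 1 and properties (i) and (ii) are due to Arthur \cite{Ar1} for $G_{iso}$, and to M{\oe}glin--Renard \cite{MR} and Ishimoto \cite{I} for $G_{an}$. The results on which \cite{Ar1} was conditional are supplied by \cite{AGIKMS} and \cite{Ha}. Unlike \cite{W5}, our proof of theorem 1 uses all this work. It also uses \cite{W5} itself. Still in characteristic $0$, the last assertion of theorem 1 is close to a comparison made by Aubert, Moussaoui and Solleveld \cite{AMS}.

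In positive characteristic, Ganapathy and Varma \cite{GV} constructed a correspondence for split classical groups, under restrictions on $p$ which exclude $p=2$. The article \cite{AMS} allows inner forms, but obtains only an injection, under a hypothesis on depths. To our knowledge, neither the bijection in general nor the character identities were known in positive characteristic.

Theorem 2 is due to Harish-Chandra \cite{HC1} and Clozel \cite{Cl1} in characteristic $0$. It is known in large characteristic, see \cite{CGH} and \cite{Ts}. For $GL(N)$, see \cite{Le}, the discussion in \cite{AGKS}, and the recent treatment of cuspidal representations in \cite{AAGKS}. We know of no earlier proof for general groups. Ours is independent of endoscopy. It combines Harish-Chandra's submersion principle \cite{HC2} with the resolutions of Meyer and Solleveld \cite{MS1}, which bound a character by a number of fixed points in the building. That bound was used in \cite{MS2} and \cite{Wi}, where the fixed points of an individual element are estimated. We estimate only their mean number, by fixing a facet and letting the element vary in its stabilizer.

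For theorem 1 we use the close fields of Deligne \cite{D2} and Kazhdan \cite{K1}. Badulescu \cite{Ba} carried character identities to positive characteristic in this way for inner forms of $GL(N)$. The use of a whole sequence of close fields comes from Li-Huerta \cite{LH}, see also \cite{BI}. The usual obstacle is to bound the depths in a packet independently of the field. Here that bound comes from the non-vanishing of certain characters, which theorem 2 provides.

\section{The results}

\subsection{Conjugacy classes and transfer factors}

Let $\mathfrak o$ be the ring of integers of $F$, $\varpi$ a uniformizer, ${\mathbb F}_q$ the residue field and $val$ the valuation. Choose $\beta\in\mathfrak o$ with $X^2+X+\beta$ irreducible modulo $\varpi$. We take $G_\sharp=SO(Q_\sharp)$, where
$$Q_{iso}=\sum_{i\leq n}x_iy_i+z^2,\qquad Q_{an}=\sum_{i\leq n-1}x_iy_i+\varpi(u^2+uw+\beta w^2)+(1-4\beta)z^2.$$
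For $n=0$ there is only the trivial group $G_{iso}$.

The characteristic polynomial of $x\in G_\sharp(F)$ has the form $(T-1)T^nR_x(T+T^{-1})$, with $R_x$ monic of degree $n$. For a monic polynomial $R$, put
$${\bf D}(R)=R(2)R(-2)disc(R),\qquad d(R)=\vert R(2)disc(R)\vert^{1/2}.$$
We call $R$ very regular if ${\bf D}(R)\neq0$, and $x$ very regular if $R_x$ is. Such an $x$ has distinct eigenvalues, and $d(R_x)^2$ is its Weyl discriminant.

Let $R$ be very regular and let $I(R)$ be the set of its monic irreducible factors. For $i\in I(R)$, let $u_i$ be a root of $i$. Put $F_i^\natural=F(u_i)$ and $F_i=F_i^\natural[T]/(T^2-u_iT+1)$. Let $sgn_i$ be the character of $F_i^{\natural\times}$ whose kernel is the group of norms from $F_i$. We call $R$ elliptic if every $F_i$ is a field.

If $R_x=R$, the image of $x-1$ is an orthogonal sum of free $F_i$-modules of rank one, on which $x$ acts as $T$. On the $i$-th summand, $Q_\sharp$ has the form $a\mapsto trace_{F_i^\natural/F}(c_i\,norm(a))$, with $c_i\in F_i^{\natural\times}$. The conjugacy classes in $G_{iso}(F)\sqcup G_{an}(F)$ with polynomial $R$ correspond bijectively to the families $(c_i)$ modulo norms. This is the usual description by the first cohomology group of the centralizer, and it holds in characteristic $2$ as well. For a monic divisor $R_2$ of $R$, put
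$$C_i=-c_iR'(u_i)R(-2),\qquad\Delta(R_2,x)=\prod_{i\in I(R_2)}sgn_i(C_i).$$

In characteristic $0$, $\Delta$ is the transfer factor of \cite{W1} proposition 1.10, in the form recalled in \cite{W5} 3.1(4). Indeed, modulo squares, our $c_i$ is the product written $2[F_k:F]c_k$ there. If $P(T)=T^nR(T+T^{-1})$ and $t$ is the class of $T$ in $F_i$, then $P(-1)=(-1)^nR(-2)$ and
$$P'(t)t^{1-n}(1+t)(t-1)^{-1}=R'(u_i)\,norm(1+t).$$
Our formula makes sense in every characteristic, and we take it as the definition of the transfer factor. We have $\Delta(R_x,x)=sgn_\sharp$. This is known in characteristic $0$ and follows in general from proposition 1.4(iii). In particular, every very regular $R$ occurs in $G_{iso}(F)$.

Let $\theta(g)=J\,{}^tg^{-1}J^{-1}$, where $J$ is the antidiagonal matrix of size $2n$ with alternating entries $\pm1$. For $\tilde x=g\theta\in GL(2n;F)\theta$, write the characteristic polynomial of $g\theta(g)$ as $T^nR_{\tilde x}(T+T^{-1})$. We call $\tilde x$ very regular if $R_{\tilde x}$ is. Every very regular $R$ arises in this way, by Hilbert's theorem 90 applied to the bilinear forms $trace(ya\bar b)$ on $\prod_iF_i$.

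\subsection{The identities}

We write $\Theta_\pi$ for the character of $\pi$, as a function on regular elements. The representation $\tau_\varphi$ has two extensions to $GL(2n;F)\rtimes\{1,\theta\}$. Properties (i) and (ii) mean that one can choose an extension $\tilde\tau_\varphi$ for each $\varphi$ so that the following two statements hold.

(1) For very regular $\tilde x$, $\Theta_{\tilde\tau_\varphi}(\tilde x)$ depends only on $R=R_{\tilde x}$. We denote it by $\Theta_\varphi(R)$, and put $\Theta_\varphi=1$ when $n=0$.

(2) For very regular $x\in G_\sharp(F)$,
$$sgn_\sharp\,d(R_x)\Theta_{\Pi_\sharp(\varphi,h)}(x)=\sum_{R_x=R_1R_2}\Delta(R_2,x)\,d(R_1)d(R_2)\,\Theta_{\varphi_1}(R_1)\Theta_{\varphi_2}(R_2),$$
where $R_j$ is monic of degree $n_j$.

The case $h=1$, $\sharp=iso$ of (2) is (i). Given (i), formula (2) is the identity 1.3(1) of \cite{W5}, now at all very regular elements.

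Call $\varphi$ discrete if $Z(\varphi)$ is finite. Its order is then at most $2^n$. We write $\tau\rtimes\pi_0$ for normalized parabolic induction. In characteristic $0$ we use the following result, from \cite{Ar1} theorems 1.5.1 and 2.2.1 and \cite{I} theorem 1.2.

(3) There are bijections satisfying (1) and (2). The representation $\pi(\varphi,\epsilon)$ is square integrable if and only if $\varphi$ is discrete. If $\varphi=\varphi'\oplus\varphi_0\oplus\varphi'^\vee$ with $\varphi_0$ symplectic, the $\pi(\varphi,\epsilon)$ are the irreducible summands of the representations $\tau_{\varphi'}\rtimes\pi(\varphi_0,\epsilon_0)$.

{\bf Remark.} By theorem 2 and Weyl's integration formula, (2) gives the usual equality of traces for any test functions with matching orbital integrals. We do not prove here that matching functions always exist in positive characteristic.

\subsection{Uniqueness}

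We admit theorem 2 until section 2. The very regular elements have a complement of measure zero. So a virtual representation is determined by its character on these elements. For the same reason, $\Theta_{\tilde\tau_\varphi}$ does not vanish identically on the very regular elements of $GL(2n;F)\theta$.

The case $h=1$ of 1.2(2) therefore determines $\Pi_{iso}(\varphi,1)$ up to sign. It is a non-zero true representation, so the sign, and with it $\tilde\tau_\varphi$, is determined too. Then 1.2(2) determines every $\Pi(\varphi,h)$. Each element of ${\bf Z}(\varphi)$ is represented by some $h$ with $h^2=1$, so Fourier inversion determines every $\pi(\varphi,\epsilon)$. This argument involves only $\varphi$ and its symplectic subrepresentations.

\subsection{Close fields}

For the rest of this section, $F={\mathbb F}_q((\varpi))$. Let $W$ be the ring of Witt vectors of ${\mathbb F}_q$. Let $F_\nu=W[1/p](\varpi_\nu)$ with $\varpi_\nu^\nu=p$, and let $\mathfrak o_\nu$ be its ring of integers. Then $\mathfrak o_\nu/\varpi_\nu^j=\mathfrak o/\varpi^j$ for $j\leq\nu$. We take $\beta\in{\mathbb F}_q$, and use its Teichm\"uller lift over $F_\nu$.

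A sequence $a_\nu\in F_\nu$ tends to $a\in F$ if there is $r$ with the following property: for each $j$ and all large $\nu$, the elements $\varpi_\nu^ra_\nu$ and $\varpi^ra$ are integral and have the same image in $\mathfrak o/\varpi^j$. The same notion applies to matrices and polynomials. Sequences may be indexed by any infinite set of integers. To extract means to shrink that set.

Let $H$ be $G_\sharp$, $GL(N)$, or a product of such groups. Over each of our fields, let $K$ be the stabilizer in $H$ of the standard lattice, with measure $1$. Let $K_m$ be the subgroup of elements congruent to $1$ modulo the $m$-th power of the uniformizer. A representation has level $\leq m$ if it has a non-zero $K_m$-fixed vector. A function $f\in C_c^\infty(H(F))$ determines, for large $\nu$, functions $f_\nu\in C_c^\infty(H(F_\nu))$. They have uniformly bounded supports, and $f_\nu(g_\nu)=f(g)$ for large $\nu$ whenever $g_\nu\to g$.

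\ass{Proposition}{(i) For $\nu$ large in terms of $m$, there is a bijection $\pi\mapsto\pi_\nu$ between the irreducible representations of level $\leq m$ of $H(F)$ and of $H(F_\nu)$. The bijections for two values of $m$ are compatible for large $\nu$. If $f$ is bi-invariant under $K_m$ and $\nu$ is large in terms of $f$, then $trace\,\pi_\nu(f_\nu)=trace\,\pi(f)$ for all these $\pi$.

For $H=G_\sharp$, the bijection preserves cuspidal, square integrable and tempered representations. It also preserves multiplicities in Jacquet modules and embeddings into induced representations. For $H=GL(2n)$, it matches the extensions to $H\rtimes\{1,\theta\}$.

(ii) If $x_\nu\to x$ with $x\in G_\sharp(F)$ very regular, then $\Theta_{\pi_\nu}(x_\nu)=\Theta_\pi(x)$ for large $\nu$. The same holds on $GL(2n)\theta$.

(iii) Let $x$ be very regular, in $G_\sharp(F)$ or in $GL(2n;F)\theta$. Every sequence of monic polynomials of degree $n$ tending to $R_x$ has, for large $\nu$, the form $R_{x_\nu}$ with $x_\nu\to x$. If $x_\nu\to x$ in $G_\sharp$, the irreducible factors of $R_{x_\nu}$ tend to those of $R_x$. For large $\nu$, corresponding algebras $F_i$ are simultaneously fields or not, and corresponding signs $sgn_i(C_i)$ are equal.}

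The proof is in section 3.

Deligne \cite{D2} identifies the quotients of $W_F$ and $W_{F_\nu}$ by their $\nu$-th upper ramification subgroups. So a parameter $\varphi$ gives, for large $\nu$, a parameter $\varphi_\nu$ with the same image. We use two known facts about $GL(N)$, see \cite{ABPS}.

(1) For large $\nu$, $(\tau_\varphi)_\nu=\tau_{\varphi_\nu}$. If $\tau_\varphi$ has level $\leq m$, then $\varphi$ is trivial on an upper ramification subgroup whose index depends only on $m$.

We also need a criterion for bounded level.

(2) Let $\sigma^\nu$ be irreducible representations of $G_\sharp(F_\nu)$, let $x\in G_\sharp(F)$ be very regular and let $a\neq0$. Suppose that, for every sequence $x_\nu\to x$, we have $\Theta_{\sigma^\nu}(x_\nu)=a$ for large $\nu$. Then the $\sigma^\nu$ have bounded level. The same holds on $GL(2n)\theta$.

To see this, fix $x_\nu\to x$. There is $l$ such that $\Theta_{\sigma^\nu}=a$ on $x_\nu K_l$ for all large $\nu$. Otherwise we could choose $\nu_1<\nu_2<\dots$ and points of $x_{\nu_l}K_l$ where the equality fails, and these points would tend to $x$. So the characteristic function of $x_\nu K_l$ has non-zero trace in $\sigma^\nu$, which proves (2).

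\subsection{The stable part of a square integrable character}

Let $\pi$ be a representation of $G_\sharp(F)$. Extend $\Theta_\pi$ by zero to the other group. For elliptic $R$, put
$$\Theta_\pi^{st}(R)=2^{-\vert I(R)\vert}sgn_\sharp\sum_x\Theta_\pi(x),$$
where $x$ runs over the conjugacy classes of both groups with $R_x=R$. The sum of the $\Delta(R_2,x)$ over these classes is zero unless $R_2=1$. So, for discrete $\varphi$, Fourier inversion of 1.2(2) gives
$$(1)\qquad\Theta^{st}_{\pi(\varphi,\epsilon)}(R)=\vert{\bf Z}(\varphi)\vert^{-1}\Theta_\varphi(R).$$
For now this is available over the fields $F_\nu$.

Let $R_\nu\to R$. By proposition 1.4(iii), representatives of the classes with polynomial $R$ lift to representatives of the classes with polynomial $R_\nu$. By 1.4(ii), for large $\nu$,
$$(2)\qquad\Theta^{st}_{\pi_\nu}(R_\nu)=\Theta_\pi^{st}(R).$$

\ass{Lemma}{If $\pi$ is irreducible and square integrable, $\Theta_\pi^{st}$ is not identically zero.}

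Proof. The trace Paley--Wiener theorem \cite{BDK} provides a pseudo-coefficient $f$ of $\pi$, as in \cite{Cl2}. Its trace is $1$ in $\pi$ and $0$ in every other irreducible tempered representation. By proposition 1.4(i), $f_\nu$ is a pseudo-coefficient of $\pi_\nu$ for large $\nu$.

Let $Z$ be the open and closed set where $val({\bf D}(R_x))\geq t$. Put $f''=f1_Z$ and $f'=f-f''$. By theorem 2, $trace\,\pi(f'')$ tends to $0$ as $t\to\infty$. Fix $t$ so that its absolute value is less than $2^{-n}$.

Write $\pi_\nu=\pi(\varphi^\nu,\epsilon^\nu)$ and $\Pi=\Pi_\sharp(\varphi^\nu,1)$. Then $\Pi$ is a sum of at most $2^n$ distinct square integrable representations, and $trace\,\Pi(f_\nu)=1$. In characteristic $0$, the regular orbital integrals of $f_\nu$ are zero at non-elliptic elements and equal to $\overline{\Theta_{\pi_\nu}}$ at elliptic ones. Also, square integrable characters are orthonormal for the elliptic inner product. See \cite{K2} and \cite{Ar2}. Hence, for large $\nu$,
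$$\vert trace\,\Pi(f''_\nu)\vert^2=\vert\langle\Theta_\Pi,1_Z\Theta_{\pi_\nu}\rangle_{ell}\vert^2\leq2^n\Vert1_Z\Theta_{\pi_\nu}\Vert^2_{ell}=2^n\,trace\,\pi_\nu(f''_\nu)<1.$$
So $trace\,\Pi(f'_\nu)\neq0$. The non-elliptic orbital integrals of $f'_\nu$ vanish. There is therefore an elliptic $x_\nu$ in the support of $f'_\nu$ with $\Theta_\Pi(x_\nu)\neq0$, that is, with $\Theta_{\varphi^\nu}(R_{x_\nu})\neq0$.

After extraction, $x_\nu$ tends to a point $x$ of the support of $f'$. This point is very regular, and it is elliptic by 1.4(iii). By (1) and (2), $\Theta_\pi^{st}(R_x)\neq0$. $\square$

\subsection{Construction of the representations}

\ass{Proposition}{For every parameter $\varphi$ of $F$ there are representations $\pi(\varphi,\epsilon)\in Irr_t$ satisfying 1.2(1) and (2), and $\pi(\varphi,\epsilon)_\nu=\pi(\varphi_\nu,\epsilon)$ for all large $\nu$.}

Proof. We start from any infinite set of indices. We treat at the same time the finitely many classes of symplectic subrepresentations $\psi$ of $\varphi$.

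By 1.4(1), after extraction there is for each $\psi$ an extension $\tilde\tau_\psi$ with $(\tilde\tau_\psi)_\nu=\tilde\tau_{\psi_\nu}$. Let $R_\nu\to R$ with $R$ very regular. For every $\tilde x$ with polynomial $R$, parts (ii) and (iii) of proposition 1.4 give $\Theta_{\psi_\nu}(R_\nu)=\Theta_{\tilde\tau_\psi}(\tilde x)$ for large $\nu$. This proves 1.2(1).

Now let $x_\nu\to x$, with $x\in G_\sharp(F)$ very regular. By 1.4(iii), the right side of 1.2(2) at $x_\nu$ equals, for large $\nu$, its value at $x$. By Fourier inversion there are functions $\Theta_\epsilon$ on very regular elements such that
$$(1)\qquad\Theta_{\pi(\varphi_\nu,\epsilon)}(x_\nu)=\Theta_\epsilon(x)\ \hbox{ for large }\nu,\hbox{ whenever }x_\nu\to x.$$
These functions satisfy 1.2(2), in place of the characters of the $\pi(\varphi,\epsilon)$.

Suppose that $\varphi$ is discrete. By 1.3, $\Theta_\varphi\neq0$, so at least one $\Theta_\epsilon$ is non-zero. By (1) and 1.4(2), the corresponding $\pi(\varphi_\nu,\epsilon)$ have bounded level. There are only finitely many square integrable representations of given level (\cite{W2} VIII.1.2). So after extraction $\pi(\varphi_\nu,\epsilon)=\pi_\nu$ for a fixed square integrable $\pi$.

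By lemma 1.5 and formulas 1.5(1) and (2), there is an elliptic $R$ with $\Theta_\varphi(R)\neq0$. But 1.5(1) applies to each of the functions $\Theta_{\epsilon'}$, since they satisfy 1.2(2). So none of them is zero. Repeating the previous argument, we obtain representations $\pi(\varphi,\epsilon')$ with $\pi(\varphi,\epsilon')_\nu=\pi(\varphi_\nu,\epsilon')$ for all $\epsilon'$, after extraction.

In general, write $\varphi=\varphi'\oplus\varphi_0\oplus\varphi'^\vee$ with $\varphi_0$ discrete. By 1.2(3), $\pi(\varphi_\nu,\epsilon)$ embeds in some $(\tau_{\varphi'})_\nu\rtimes\pi(\varphi_0,\epsilon_0)_\nu$. By Frobenius reciprocity and Jacquet's lemma, its level is bounded. By 1.4(i), it corresponds to an irreducible summand of $\tau_{\varphi'}\rtimes\pi(\varphi_0,\epsilon_0)$. There are finitely many such summands. After extraction we get a fixed one, which we call $\pi(\varphi,\epsilon)$.

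By (1) and 1.4(ii), $\pi(\varphi,\epsilon)$ has character $\Theta_\epsilon$. So 1.2(2) holds. By 1.3, the result does not depend on the indices chosen. Since the initial infinite set was arbitrary, the last assertion holds for all large $\nu$. $\square$

\subsection{Bijectivity}

Injectivity follows from proposition 1.6 and injectivity over $F_\nu$.

Let $\pi$ be square integrable, and write $\pi_\nu=\pi(\varphi^\nu,\epsilon^\nu)$. After extraction, the order of ${\bf Z}(\varphi^\nu)$ is a constant $z$. By lemma 1.5, choose $\tilde x$ with $R_{\tilde x}$ elliptic and $\Theta_\pi^{st}(R_{\tilde x})\neq0$. For every sequence $\tilde x_\nu\to\tilde x$, formulas 1.5(1) and (2) give
$$\Theta_{\tilde\tau_{\varphi^\nu}}(\tilde x_\nu)=z\,\Theta_\pi^{st}(R_{\tilde x})$$
for large $\nu$. By 1.4(2) and (1), the $\varphi^\nu$ are trivial on an upper ramification subgroup of fixed index.

The field $F$ has only finitely many discrete parameters with that property, because their irreducible summands are self-dual, of bounded dimension and bounded conductor. After extraction, $\varphi^\nu=\varphi_\nu$ and $\epsilon^\nu=\epsilon$ for a fixed pair $(\varphi,\epsilon)$. Then $\pi=\pi(\varphi,\epsilon)$.

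Any tempered $\pi$ embeds in some $\tau_{\varphi'}\rtimes\pi_0$, with $\tau_{\varphi'}$ tempered and $\pi_0=\pi(\varphi_0,\epsilon_0)$ square integrable. Put $\varphi=\varphi'\oplus\varphi_0\oplus\varphi'^\vee$. By 1.4(i) and 1.2(3), for large $\nu$, $\pi_\nu$ is one of the $\pi(\varphi_\nu,\epsilon)$. So $\pi$ is one of the $\pi(\varphi,\epsilon)$.

This proves theorem 1, apart from its last assertion, which is the subject of section 4.

\section{Proof of theorem 2}

\subsection{Notation}

In this section $F$ is arbitrary. Embed $H^+$ in some $GL(V)$. Let $H$ be its identity component, and $\tilde H$ a component having a rational point. Let $A$ be a maximal split torus of $H$, and let $P_0$ and $B$ be opposite minimal parabolic subgroups containing $A$. Let $A^+$ be the set of values at $\varpi$ of the cocharacters of $A$ which are dominant for $P_0$. For $a\in A^+$, let $\vert a\vert$ be the maximum of $val(\alpha(a))$ over the simple roots $\alpha$.

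Let $K$ be the maximal compact subgroup attached to a special vertex $o$ of the apartment of $A$. Choose a lattice $L\subset V$ which is stable under $K$ and graded by the weights of $A$. Any lattice stable under the Bruhat--Tits group scheme of $K$ will do. Put ${\cal M}=End(L)$ and
$$K_j=H(F)\cap(1+\varpi^j{\cal M}),\quad B_j=B(F)\cap K_j,\quad\mathfrak h_j=\mathfrak h\cap\varpi^j{\cal M},\quad\mathfrak b_j=\mathfrak b\cap\varpi^j{\cal M}.$$
For $j\geq1$, $K_j$ is normal in $K$ and has an Iwahori decomposition with respect to each standard parabolic subgroup. We have $a^{-1}B_ja\subset B_j$ for $a\in A^+$. Write $e_S$ for the Haar probability measure of a compact group $S$, and put $e_j=e_{K_j}$. Since $H$ and $B$ are smooth, there is an integer $c\geq0$ such that

(1) for $j>c$, the sets $K_j-1$ and $\mathfrak h_j$ have the same image in ${\cal M}/\varpi^{2j-c}{\cal M}$, and so do $B_j-1$ and $\mathfrak b_j$.

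Let $(\pi,E)$ be a representation of finite length of $H^+(F)$. It is admissible. By the Cartan decomposition, $H(F)=KA^+\Omega_0$ with $\Omega_0$ compact. So, for all large $m$,
$$(2)\qquad E=\sum_{k\in K,\,a\in A^+}\pi(ka)E^{K_m}.$$
We fix such an $m\geq1$. The letter $C$ denotes positive constants, which may change from line to line.

For $y\in\tilde H$, let $D(y)$ be the lowest coefficient of the polynomial $det(X+1-Ad(y))$ which is not identically zero on $\tilde H$. Call $y$ regular if $D(y)\neq0$. The non-regular elements form a set of measure zero.

Over $\bar F$, any $y$ normalizes a Borel subgroup $B'=TN'$, by Steinberg's theorem. Write $y=ny_0$, where $n\in N'$ and $y_0$ normalizes $B'$ and $T$. Then $D(y)$ is a non-zero constant times $det(1-Ad(y_0);\mathfrak h/\mathfrak t)$. If $y$ is regular, $1-Ad(y_0)$ is bijective on each step of the height filtration of $N'$, so $y$ is conjugate to $y_0$. This description also shows that the very regular elements of 1.1 are regular.

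\subsection{Transversality}

\ass{Lemma}{(i) If $y$ is regular, then $(Ad(y^{-1})-1)\mathfrak h+\mathfrak b=\mathfrak h$.

(ii) Let $\Omega\subset\tilde H(F)$ be compact. There are $C,\eta>0$ such that, for all $y\in\Omega$ and all $t$,
$$e_{B_m}\{g\in B_m;\ val(D(yg))\geq t\}\leq Cq^{-\eta t}.$$}

Proof. We prove (i) over $\bar F$, with any Borel subgroup $B'$ in place of $B$. By 2.1, $(Ad(y^{-1})-1)\mathfrak h$ contains all the root spaces of some maximal torus $T$. A linear form which vanishes on this subspace is fixed by $T$. So its orbit under $H$ is closed. If it also vanishes on $\mathfrak b'$, a regular cocharacter of $B'$ contracts it to $0$. It is then zero. This proves (i).

Fix a regular $x$ and a Borel subgroup $B'\subset B$ over $\bar F$. By what precedes, the map $(h,g)\mapsto hxh^{-1}g$ from $H\times B'$ to $\tilde H$ is submersive. Its image is an open union of double cosets of $B'$. It contains the normalizer of $B'$ in $\tilde H$, since some conjugate of $x$ normalizes $B'$. By Borel's fixed point theorem, every non-empty closed union of double cosets contains this normalizer. So the map is onto. In other words, every coset $yB'$ contains a conjugate of $x$.

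Therefore none of the functions $g\mapsto D(yg)$ on $B$ is zero. For $y\in\Omega$, they form a compact subset of ${\cal E}-\{0\}$, where ${\cal E}$ is a finite-dimensional space of regular functions on $B$.

Let $\phi_0\in{\cal E}-\{0\}$ and $g_0\in B_m$. Since $B$ is smooth and connected, the germ of $\phi_0$ at $g_0$ is non-zero. Choose analytic coordinates in which $\phi_0$ has finite order $d$ along the first axis. By the Weierstrass preparation theorem, near $(\phi_0,g_0)$ the function $(\phi,g)\mapsto\phi(g)$ is a unit times a monic polynomial of degree $d$ in the first coordinate. If $d\geq1$, such a polynomial has absolute value $\leq\varepsilon$ only on a set of measure $O(\varepsilon^{1/d})$, since the variable must then be within $\varepsilon^{1/d}$ of a root. The case $d=0$ is trivial. Fubini's theorem and compactness give (ii). $\square$

\subsection{The rate of local constancy}

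Let $\Omega\subset\tilde H(F)$ be compact and stable under conjugation by $K$. Choose $b\geq0$ such that $y^{\pm1}{\cal M}y^{\mp1}\subset\varpi^{-b}{\cal M}$ for $y\in\Omega$. For regular $y\in\Omega$, let $\delta=\delta(y)\geq0$ be the least integer such that
$$\mathfrak h_\delta\subset(Ad(z^{-1})-1)\mathfrak h_0+\mathfrak b_0$$
for all $K$-conjugates $z$ of $y$. Put
$$l(y)=m+2\delta(y)+3b+c+1,\qquad T_y=\int_{K_m}\pi(hyh^{-1})\,de_m(h).$$
The next lemma is a quantitative form of the argument of \cite{HC2}.

\ass{Lemma}{We have $T_yE\subset E^{K_{l(y)}}$ and $l(y)\leq C(1+\vert val(D(y))\vert)$. On regular elements, the character of $\pi$ is the locally constant function $\Theta_\pi(y)=trace\,T_y$. It equals $trace\,\pi(e_jye_j)$ for $j\geq l(y)$.}

Proof. Let $z$ be $K$-conjugate to $y$. Let $\mu_{i,z}$ be the image of $e_i\otimes e_{B_i}$ under $(h,g)\mapsto hzh^{-1}g$. Put $i_0=m+\delta+2b+c+1$. Take $i\geq i_0$ and put $i'=2i-2b-c$, so that $i'\geq i+\delta+1$. For $h=1+X\in K_i$ and $g=1+Y\in B_i$,
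$$z^{-1}hzh^{-1}g\equiv1+z^{-1}Xz-X+Y\pmod{\varpi^{i'}{\cal M}}.$$
So the left side defines a homomorphism $K_i\times B_i\to K_{i-b}/K_{i'}$. By 2.1(1) and the definition of $\delta$, its image contains $K_{i+\delta}/K_{i'}$. Hence $\mu_{i,z}*e_{i'}$ is right invariant under $K_{i+\delta}$, and
$$\mu_{i,z}*e_{i+\delta+1}=\mu_{i,z}*e_{i+\delta}.$$

The measure $\mu_{m,z}$ is an average of the measures $\mu_{i,hzh^{-1}}*e_{B_m}$, for $h\in K_m$. Also $e_{B_m}$ commutes with every $e_j$. So $\mu_{m,z}$ satisfies the same equality, for every $i\geq i_0$. It is therefore right invariant under $K_{i_0+\delta}$. Its support lies in $\Omega K$, so it is left invariant under $K_{i_0+\delta+b}=K_{l(y)}$.

For $v\in E^{K_m}$ and $a\in A^+$, the vector $\pi(a)v$ is fixed by $B_m$. So, for $k\in K$,
$$T_y\pi(ka)v=\pi(k)\pi(\mu_{m,k^{-1}yk})\pi(a)v\in E^{K_{l(y)}}.$$
By 2.1(2), this proves the first assertion.

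Consider the maximal minors of the linear map $(X,Y)\mapsto Ad(y^{-1})X-X+Y$ from $\mathfrak h\oplus\mathfrak b$ to $\mathfrak h$. By lemma 2.2(i) and the Nullstellensatz, the ideal which they generate contains a power of $D$. This gives the bound on $\delta(y)$, hence on $l(y)$.

For $j\geq l(y)$, we have $trace\,\pi(e_jye_j)=trace(\pi(e_j)T_y\pi(e_j))=trace\,T_y$. Since $l$ is locally bounded on regular elements, the remaining assertions follow. $\square$

\subsection{Elements having a fixed point in the building}

Let ${\cal B}$ be the reduced building of $H$.

\ass{Proposition}{If $y_0\in\tilde H(F)$ fixes a point of ${\cal B}$, the character of $\pi$ is given by an integrable function near $y_0$.}

Proof. The stabilizer of that point in $H(F)$ has a largest compact subgroup $J$. It is open and normalized by $y_0$. Put $U=y_0J$. A power of $y_0$ lies in $Z_H(F)J$, where $Z_H$ is the centre of $H$.

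There is a finite set ${\cal F}$ of facets, containing $o$ and a chamber, such that every facet has the form $ka\sigma_0$ with $k\in K$, $a\in A^+$ and $\sigma_0\in{\cal F}$. Increase $m$ so that $K_m$ is contained in $J$ and fixes these facets pointwise.

For $r\geq m$, let $J_r$ be the intersection of the conjugates of $K_r$ under the group generated by $U$. Then $K_{r+C}\subset J_r\subset K_r$. Let $\Sigma_r$ be the fixed point set of $J_r$ in ${\cal B}$. Since $J_r$ fixes a chamber pointwise, it preserves types. So $\Sigma_r$ is a convex subcomplex. It increases with $r$, and is stable under $y_0$ and $J$.

If $r\geq C(1+\vert a\vert)$, then $a^{-1}K_ra\subset K_m$, so $ka\sigma_0\in\Sigma_r$. Conversely, if $ka\sigma_0\in\Sigma_r$, then $a^{-1}K_{r+C}a$ fixes $\sigma_0$. Looking at the simple root subgroups, we get $\vert a\vert\leq r+C$. Consequently

(1) $\Sigma_r$ is finite, and consists of at most $Cr^{\dim A}$ orbits of facets under $J$.

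Let $U_\sigma$ be the groups of Schneider and Stuhler \cite{SS} attached to the facets $\sigma$. Take their depth so large that $U_o\subset K_m$. Put $E_r=\sum_{\sigma\in\Sigma_r}E^{U_\sigma}$. These finite-dimensional spaces are stable under $y_0$ and $J$, and they exhaust $E$. For $y\in U$, put $\chi_r(y)=trace(\pi(y)\vert E_r)$.

By \cite{MS1} theorem 2.4, for a convex subcomplex such as $\Sigma_r$, the oriented chain complex with coefficients $E^{U_\sigma}$ is a resolution of $E_r$. It is equivariant under $y$. So $\chi_r(y)$ is a sum of terms $\pm trace(\pi(y)\vert E^{U_\sigma})$, one for each $\sigma\in\Sigma_r$ stable under $y$. The dimensions of the $E^{U_\sigma}$ are bounded. So are the eigenvalues of $\pi(y)$, because a fixed power of $y$ lies in $zJ$ for a fixed $z\in Z_H(F)$. Let $\Sigma_r^y$ be the set of facets of $\Sigma_r$ stable under $y$. We obtain
$$(2)\qquad\vert\chi_r(y)\vert\leq C\vert\Sigma_r^y\vert.$$

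We next show that

(3) if $l\geq m$ and $r\geq Cl$, then $E^{K_l}\subset E_r$.

Let $\alpha$ be a simple root and $N$ the unipotent radical of the corresponding maximal parabolic subgroup. Choose $a_\alpha\in A^+$ with $val(\alpha(a_\alpha))>0$, killed by the other simple roots. The Iwahori decomposition gives $e_ma_\alpha e_m=e_{K_m\cap N}a_\alpha e_m$. Suppose $a=a'a_\alpha$ with $a'\in A^+$ and $val(\alpha(a'))\geq l$. Then $a'(K_m\cap N)a'^{-1}\subset K_l$, so $e_lae_m=e_la'e_ma_\alpha e_m$. Hence $\pi(e_la)E^{K_m}\subset\pi(e_la')E^{K_m}$.

By 2.1(2) and iteration, $E^{K_l}$ is spanned by the spaces $\pi(e_l)\pi(ka)E^{K_m}$ with $\vert a\vert\leq l+C$. Now $\pi(ka)E^{K_m}\subset E^{U_{kao}}\subset E_r$ if $r\geq Cl$, and $E_r$ is stable under $K_l$. This proves (3).

Let $y\in U$ be regular and put $t=val(D(y))$. By (3) and lemma 2.3, there is an integer $r(t)\leq C(1+\vert t\vert)$ such that $T_yE\subset E_r$ for $r\geq r(t)$. For such $r$, $\chi_r(y)=trace(T_y\vert E_r)=\Theta_\pi(y)$. Together with (2), this gives
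$$(4)\qquad\lim_r\chi_r(y)=\Theta_\pi(y),\qquad\sup_r\vert\chi_r(y)\vert\leq C\vert\Sigma^y_{r(t)}\vert.$$

It remains to integrate the last bound. Let $U(t)$ be the set of $y\in U$ with $val(D(y))\geq t$. It is stable under conjugation by $J$. Let $\sigma=ka\sigma_0$ be a facet, with stabilizer $J_\sigma$ in $J$. Then
$$\int_{U(t)}\vert\{\sigma'\in J\sigma;\ y\sigma'=\sigma'\}\vert\,dy=[J:J_\sigma]\,mes\{y\in U(t);\ y\sigma=\sigma\}.$$
The set of $y\in U$ with $y\sigma=\sigma$ is empty or is one coset of $J_\sigma$. Since $a^{-1}B_ma\subset K_m$, the group $J_\sigma$ contains $kB_mk^{-1}$. So this coset is stable under right translation by $kB_mk^{-1}$. For $g\in B_m$ we have $D(ykgk^{-1})=D(k^{-1}ykg)$, and $k^{-1}yk$ stays in a fixed compact set. By lemma 2.2(ii) and Fubini's theorem,
$$mes\{y\in U(t);\ y\sigma=\sigma\}\leq Cq^{-\eta t}mes(J_\sigma).$$
So each $J$-orbit contributes at most $Cq^{-\eta t}mes(J)$, with constants independent of the orbit. By (1),
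$$\int_{U(t)}\vert\Sigma_r^y\vert\,dy\leq Cr^{\dim A}q^{-\eta t}.$$
The function $val\circ D$ is bounded below on $U$, say by $t_0$. From (4) we get
$$\int_U\sup_r\vert\chi_r(y)\vert\,dy\leq C\sum_{t\geq t_0}(1+\vert t\vert)^{\dim A}q^{-\eta t}<\infty.$$

For $f\in C_c^\infty(U)$, we have $trace\,\pi(f)=\int f\chi_r$ as soon as $E_r$ contains $\pi(f)E$. By dominated convergence, $\Theta_\pi$ is integrable on $U$ and $trace\,\pi(f)=\int f\Theta_\pi$. $\square$

\subsection{The general case}

We reduce to proposition 2.4 by the method of Deligne \cite{D1} and Casselman \cite{Ca}. Let $y_0\in\tilde H(F)$. Decompose $V=\oplus_\rho V_\rho$ according to the absolute values $\rho$ of the eigenvalues of $y_0$.

A suitable power of $y_0$ lies in $H(F)$ and has a rational semisimple part, which belongs to a maximal $F$-torus. The valuations of characters at this semisimple part define, up to a positive multiple, an $F$-cocharacter of $H$ whose weight spaces are the $V_\rho$. Let $M$ be its centralizer in $H$. Let $MN$ and $M\bar N$ be the associated parabolic subgroups, with $N$ contracted by $y_0$. Let $M^+$ be the algebraic group generated by $M$ and $y_0$. A power of $y_0$ is compact modulo the centre of $M$. So $y_0$ fixes a point in the reduced building of $M$.

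Starting from any norm $\Vert.\Vert_0$ on $V$, define
$$\Vert v\Vert=\max_\rho\sup_{j\in{\mathbb Z}}\rho^{-j}\Vert y_0^jv_\rho\Vert_0.$$
For $r\geq1$, let $S_r$ be the group of $h\in H(F)$ with $\Vert h-1\Vert\leq q^{-r}$ for the operator norm. The $S_r$ are normal in $S_1$, form a basis of neighbourhoods of $1$, and have Iwahori decompositions for $N,M,\bar N$. Every $y\in Y=y_0(S_1\cap M)$ multiplies the norm on $V_\rho$ by $\rho$. So $y$ normalizes $S_r\cap M$, contracts $S_r\cap N$ and expands $S_r\cap\bar N$.

Let $E_N$ be the unnormalized Jacquet module. It has finite length under $M^+(F)$. By Jacquet's lemma, $E^{S_r}$ maps onto $E_N^{S_r\cap M}$. For $y\in Y$, the $k$-th power of $\pi(e_{S_r}y)$ acts on $E^{S_r}$ as $\pi(y^k)\pi(e_{y^{-k}(S_r\cap N)y^k})$. So $\pi(e_{S_r}y)$ is nilpotent on the kernel of this surjection, and induces the action of $y$ on the quotient. Put $t_r(y)=trace\,\pi(e_{S_r}ye_{S_r})$ for all $y\in\tilde H(F)$. We conclude that, for $y\in Y$, $t_r(y)$ is the average of the character of $E_N$ over $y(S_r\cap M)$.

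By proposition 2.4 for $M^+$, these averages converge in $L^1$ on a neighbourhood of $y_0$ in $Y$. The functions $t_r$ are invariant under conjugation by $S_1$. The conjugation map $S_1\times Y\to\tilde H(F)$ is submersive at $(1,y_0)$, since $1-Ad(y_0)$ is invertible on $\mathfrak h/\mathfrak m$. So the $t_r$ converge in $L^1$ on a neighbourhood of $y_0$ in $\tilde H(F)$. For any test function $f$ on $\tilde H(F)$, we have $trace\,\pi(f)=\int ft_r$ for large $r$. The limit therefore represents the character. This proves theorem 2. $\square$

\section{Proof of proposition 1.4}

\subsection{Limits}

We return to the fields of 1.4. Our groups and their standard parabolic subgroups come from smooth group schemes over $\Lambda=W[t,t^{-1}]$, by sending $t$ to $\varpi$ or to $\varpi_\nu$.

Limits commute with sums and products. If $a_\nu\to a\neq0$, then $val(a_\nu)=val(a)$ for large $\nu$, and $a_\nu^{-1}\to a^{-1}$. Bounded sequences have convergent subsequences. Newton's method gives the following form of Hensel's lemma.

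(1) Let $X\to Y$ be a morphism of affine $\Lambda$-schemes of finite type, smooth at $x\in X(F)$. Every sequence tending to the image of $x$ lifts, for large $\nu$, to a sequence tending to $x$.

In particular, every $g\in H(F)$ is a limit of elements $g_\nu\in H(F_\nu)$. Fix $m$ and a bound on the entries of $g$ and $g^{-1}$. For large $\nu$, the map $gK_m\mapsto g_\nu K_m$ is a bijection between the finite sets of cosets satisfying that bound. It is surjective because bounded sequences have convergent subsequences. This defines $f\mapsto f_\nu$. For fixed $f$ and $f'$, we have $(f*f')_\nu=f_\nu*f'_\nu$ for large $\nu$.

\subsection{Hecke algebras}

The isomorphism below is that of Kazhdan \cite{K1}, extended to non-split groups by Ganapathy \cite{Ga}. We recall the argument to show that it is compatible with our limits.

The standard lattice is maximal for $Q_\sharp$. So $K$ is a special maximal compact subgroup, and $H(F)$ is the disjoint union of the $KaK$, $a\in A^+$. Let ${\cal H}_m$ be the Hecke algebra of $K_m$, and put $[g]=e_mge_m$. We have $[kak']=[k][a][k']$ for $k,k'\in K$, and $[a][a']=[aa']$ for $a,a'\in A^+$. So ${\cal H}_m$ is generated by the $[k]$ and by the $[a]$ for $a$ in a finite generating set of the monoid $A^+$.

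By \cite{BD}, ${\cal H}_m$ is a finite module over its centre, which is a finitely generated algebra. So ${\cal H}_m$ is finitely presented. By 3.1, for large $\nu$ its defining relations hold over $F_\nu$. We get a homomorphism $\kappa_\nu$ with
$$\kappa_\nu[kak']=[k_\nu a_\nu k'_\nu]\quad\hbox{for all }k,k'\in K,\ a\in A^+.$$

It maps the set of double cosets of $K_m$ in $KaK$ onto the analogous set over $F_\nu$. The double cosets in $KaK$ all have the measure of $K_maK_m$. The ratio $mes(K_maK_m)/mes(K_m)$ is a value of the modulus character. The measure of $KaK$ is given by the affine Weyl group and its parameters. These numbers, and $[K:K_m]$, are the same over both fields. So the two sets have the same cardinality, and $\kappa_\nu$ is an isomorphism.

For fixed $f\in{\cal H}_m$, we have $\kappa_\nu(f)=f_\nu$ for large $\nu$. This gives the bijection $\pi\mapsto\pi_\nu$ and the equality of traces. Compatibility for different $m$, and with $\theta$, is checked on generators. An extension to $H\rtimes\{1,\theta\}$ is determined by the action of $\theta$ on the $K_m$-fixed vectors, so extensions correspond.

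Corresponding $K_m$-bi-invariant matrix coefficients take the same values on corresponding double cosets, which have the same measure. So compact support, square integrability, and integrability to every power $2+\varepsilon$ are preserved. For $G_\sharp$, these properties characterize cuspidal, square integrable and tempered representations.

Finally, let $MN$ be a standard parabolic subgroup. Let $z\in A^+$ be central in $M$ and strictly contracting on $N$. The space $E_N^{K_m\cap M}$ is the quotient of $E^{K_m}$ by the generalized kernel of $[z]$. On it, $[g]$ induces the element $e_{K_m\cap M}ge_{K_m\cap M}$, for $g\in K\cap M$ and for $g\in A^+$. These elements, with the inverse of the one attached to $z$, generate the Hecke algebra of $K_m\cap M$. So $\kappa_\nu$ commutes with Jacquet functors. By \cite{BD} 3.9, the representations of $M(F)$ generated by their $(K_m\cap M)$-fixed vectors form a direct factor of the category of smooth representations, equivalent to the category of modules over that algebra. Frobenius reciprocity now completes the proof of (i).

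\subsection{Characters}

Let $\pi$ have level $\leq m$. Since $H=KA^+K$, relation 2.1(2) holds for $\pi$ and for $\pi_\nu$ with this $m$. Let $x_\nu\to x$ with $x$ very regular. We apply lemma 2.3 over each field to the $K$-conjugacy class of $x_\nu$. In the twisted case, embed $GL(2n)\rtimes\{1,\theta\}$ in $GL(4n)$ by $g\mapsto diag(g,\theta(g))$, with $\theta$ exchanging the two blocks.

The constant $b$ is bounded independently of $\nu$. So is $c$, because $H$ and $B$ are smooth over $\Lambda$ and $c$ is controlled by the valuations of Jacobian minors at the identity. Suppose that $\delta(x_\nu)$ were unbounded. After extraction, the $K$-conjugates responsible would tend to a conjugate $y$ of $x$. One of the minors considered in 2.3 is non-zero at $y$. Its valuation along the sequence is eventually constant, which is a contradiction.

So there is a single $l$ such that, for large $\nu$,
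$$\Theta_{\pi_\nu}(x_\nu)=trace\,\pi_\nu(e_lx_\nu e_l)=trace\,\pi(e_lxe_l)=\Theta_\pi(x).$$
The same equalities hold for extensions. This proves (ii).

\subsection{Conjugacy classes}

The map $x\mapsto R_x$ is smooth at very regular points. This can be checked over $\bar F$ on the diagonal torus, or on its translate by $\theta$. There it follows from the fact that $t\mapsto t+t^{-1}$ is \'etale where $t^2\neq1$. So 3.1(1) gives the first assertion of (iii).

Multiplication of monic polynomials is \'etale at coprime factors. So factorizations of a separable polynomial lift to any sequence tending to it. Conversely, monic factors of a bounded sequence of monic polynomials are bounded. So factorizations pass to the limit after extraction. Apply this to $R_x$ and to $T^nR_x(T+T^{-1})$. It gives the assertions on the irreducible factors and on the algebras $F_i$.

The projector onto the $i$-th summand of the image of $x_\nu-1$ is a polynomial in $x_\nu$ with convergent coefficients. So a generator $v$ of the $i$-th summand for $x$ is a limit of generators $v_\nu$. The element $c_i$ is determined by the traces $trace_{F_i/F}(c_iT^j)$, which are the values of the polar form on $(x^jv,v)$. Hence the elements $c_{i,\nu}$ and $C_{i,\nu}$ tend to $c_i$ and $C_i$, in the bases given by powers of $u_i$.

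If $C_i$ is a norm, so is $C_{i,\nu}$ for large $\nu$, by 3.1(1). Conversely, suppose that $F_i$ is a field and that $C_{i,\nu}$ is a norm for infinitely many $\nu$. Scale a non-zero solution of $norm(y)=C_{i,\nu}norm(z)$ so that its largest coordinate is a unit. After extraction, we get a non-zero solution of $norm(y)=C_i\,norm(z)$. As $F_i$ is a field, $z\neq0$, so $C_i$ is a norm. This proves (iii). $\square$

\section{Comparison with Lusztig's representations}

\subsection{Multiplicities in Jacquet modules}

For $\zeta=\pm1$, let $\chi_\zeta$ be the unramified character with $\chi_\zeta(\varpi)=\zeta$. Let $S_a$ be the irreducible representation of $SL(2;{\mathbb C})$ of dimension $a$. An unramified parameter has good parity if it is a sum of terms $\chi_\zeta\otimes S_a$ with $a$ even. The letter $\xi$ denotes a character $\chi_\zeta\vert.\vert^x$ with $x\in\frac12+{\mathbb Z}$, which we identify across fields with the pair $(\zeta,x)$. Let $Jac_\xi\pi$ be the coefficient of $\xi$ in the semisimplified normalized Jacquet module of $\pi$ for the Levi subgroup $GL(1)\times G_{n-1,\sharp}$.

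We normalize $\pi^{Lu}$ as in \cite{W4}. Lusztig's construction applies to every $F$ and has the following properties, see \cite{L} and \cite{So}.

(1) The cuspidal unipotent representations $\sigma_k$ are indexed by pairs $k=(k^+,k^-)\in{\mathbb N}^2$. The representation $\sigma_k$ occurs in rank $\frac12\sum_\zeta k^\zeta(k^\zeta+1)$, and $\chi_\zeta\vert.\vert^{k^\zeta+1/2}\rtimes\sigma_k$ is reducible for each $\zeta$.

Let $\mu(\xi_1,\dots,\xi_r,k;\pi)$ be the multiplicity of $\sigma_k$ in $Jac_{\xi_r}\cdots Jac_{\xi_1}\pi$.

(2) If $\varphi$ has good parity, the cuspidal support of $\pi^{Lu}(\varphi,\epsilon)$ consists of characters $\xi$ and one $\sigma_k$. Its multiplicities $\mu$ are independent of $F$.

Indeed, these are weight multiplicities in geometrically defined modules over graded Hecke algebras, in which $q$ enters only through the scaling factor $\log q$.

(3) Let $\varphi=\varphi'\oplus\varphi_0\oplus\varphi'^\vee$ be unramified, where $\varphi_0$ is the sum of all the summands of good parity. Then $\pi^{Lu}(\varphi,\epsilon)=\tau_{\varphi'}\rtimes\pi^{Lu}(\varphi_0,\epsilon)$.

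The following lemma is a standard use of highest derivatives, see \cite{J}.

\ass{Lemma}{Let $\pi$ and $\pi'$ be irreducible, with the same multiplicities $\mu$, not all zero. Then $\pi\simeq\pi'$.}

Proof. They have the same cuspidal support, made of characters $\xi$ and one $\sigma_k$. We use induction on $n$, the cuspidal case being clear. Choose $\xi$ and $j\geq1$ with $Jac_\xi^j\pi\neq0$ and $Jac_\xi^{j+1}\pi=0$. The same conditions hold for $\pi'$.

Then $\pi$ embeds in $\xi\times\dots\times\xi\rtimes\pi_0$, with $j$ factors $\xi$, where $\pi_0$ is irreducible and $Jac_\xi\pi_0=0$. Since $\xi\neq\xi^{-1}$, the geometric lemma shows that $Jac_\xi^j$ of this induced representation is $j!\,\pi_0$. All of it comes from one irreducible constituent of the Jacquet module for $GL(j)\times G_{n-j,\sharp}$, because $\xi\times\dots\times\xi$ is irreducible. So $\pi$ is the only constituent not killed by $Jac_\xi^j$, and $Jac_\xi^j\pi=j!\,\pi_0$.

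Define $\pi'_0$ in the same way. It has the same multiplicities as $\pi_0$. By induction $\pi_0\simeq\pi'_0$, and so $\pi\simeq\pi'$. $\square$

\subsection{Characteristic zero}

Assume that $F$ has characteristic $0$. Let $\psi$ be any discrete parameter and let $\xi=\chi_\zeta\vert.\vert^x$. We use the following formula, which goes back to M{\oe}glin, see \cite{X} sections 6 and 7.

(1) $Jac_\xi\Pi_{iso}(\psi,1)=0$, unless $x>0$ and $\psi$ contains $\chi_\zeta\otimes S_{2x+1}$. In that case it equals $\Pi_{iso}(\psi_-,1)$, where $\psi_-$ is obtained by replacing this summand with $\chi_\zeta\otimes S_{2x-1}$.

For stable virtual representations $\Pi_1$ and $\Pi_2$, let ${\cal T}(\Pi_1\otimes\Pi_2)$ be the virtual representation of the two groups whose character is given by 1.2(2), with the characters of the $\Pi_j$ in place of the $\Theta_{\varphi_j}$. Transfer commutes with parabolic induction. It also satisfies
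$$(2)\qquad Jac_\xi{\cal T}(\Pi_1\otimes\Pi_2)={\cal T}(Jac_\xi\Pi_1\otimes\Pi_2+\Pi_1\otimes Jac_\xi\Pi_2).$$
This is a case of a result of Hiraga \cite{Hi}. Here it follows by applying Casselman's formula \cite{Ca} to 1.2(2) at $(t,x')\in GL(1)\times G_{n-1,\sharp}$, with $\vert t\vert$ small. The new factor $U-u$ of $R$, where $u=t+t^{-1}$, divides either $R_1$ or $R_2$. It multiplies each of the other $C_i$ by $(u-u_i)(u+2)$, which is a norm.

From (1) and (2) we get $Jac_\xi\Pi(\psi,h)=\Pi(\psi_-,h_-)$ in the non-zero case of (1), and $0$ otherwise. Here $h\mapsto h_-$ is the natural surjection ${\bf Z}(\psi)\to{\bf Z}(\psi_-)$. So, in the non-zero case,

(3) $Jac_\xi\pi(\psi,\epsilon)=\pi(\psi_-,\epsilon_-)$ if $\epsilon$ comes from a character $\epsilon_-$ of ${\bf Z}(\psi_-)$, and is zero otherwise.

Let $\psi_k=\oplus_\zeta\chi_\zeta\otimes(S_2\oplus S_4\oplus\dots\oplus S_{2k^\zeta})$. Let $\epsilon_k$ take the value $(-1)^j$ on the generator attached to $\chi_\zeta\otimes S_{2j}$. We claim that

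(4) if $\sigma$ is cuspidal, has the rank of $\sigma_k$, and for each $\zeta$ occurs in $Jac_\xi\delta$ for $\xi=\chi_\zeta\vert.\vert^{k^\zeta+1/2}$ and some square integrable $\delta$, then $\sigma=\pi(\psi_k,\epsilon_k)$.

Write $\sigma=\pi(\psi,\epsilon)$. Applying (3) to $\delta$, we see that $\psi$ contains $\chi_\zeta\otimes S_{2k^\zeta}$ when $k^\zeta>0$. Now apply (3) to $\sigma$, which is cuspidal. If $\psi$ contains $\chi_\zeta\otimes S_a$ with $a>2$ even, it also contains $\chi_\zeta\otimes S_{a-2}$, and $\epsilon$ takes opposite values on the two generators. For $a=2$, the value of $\epsilon$ is $-1$. Comparing dimensions gives (4).

By 4.1(1), the representation $\sigma_k$ satisfies the hypotheses of (4). So $\sigma_k=\pi(\psi_k,\epsilon_k)$.

We now show that

(5) for $\varphi$ of good parity, the multiplicities $\mu$ of $\pi(\varphi,\epsilon)$ are independent of $F$.

Consider more generally symplectic sums $\varphi$ of terms $\chi_\zeta\vert.\vert^y\otimes S_a$ with $y+a/2\in{\mathbb Z}$. Write $\varphi=\varphi'\oplus\varphi_0\oplus\varphi'^\vee$ with $\varphi_0$ discrete. Let $S(\varphi)$ be the virtual representation induced from $\Pi_{iso}(\varphi_0,1)$ and from the twisted Steinberg representations attached to the summands of $\varphi'$. For bounded $\varphi$ it is $\Pi_{iso}(\varphi,1)$.

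By the geometric lemma, $Jac_\xi S(\varphi)$ is a sum of terms of two kinds. In the first, an endpoint is removed from one of the segments of $\varphi'$. In the second, (1) is applied to $\varphi_0$. So $Jac_\xi S(\varphi)$ is a combination of elements $S(\varphi'')$, with coefficients independent of $F$. By (2), the iterated Jacquet modules of $\Pi(\varphi,h)$ are combinations of elements ${\cal T}(S(\psi_1)\otimes S(\psi_2))$, again with coefficients independent of $F$.

If $\psi_1$ or $\psi_2$ is not discrete, such an element is zero or properly induced, so it does not contain $\sigma_k$. Otherwise it is $\Pi(\psi_1\oplus\psi_2,h')$ for the corresponding $h'$. It then contains $\sigma_k$ with multiplicity $\epsilon_k(h')$ if $\psi_1\oplus\psi_2=\psi_k$, and with multiplicity $0$ if not. Fourier inversion gives (5).

Take a field of characteristic $0$ with $p>6n+4$. Over it, Lusztig's representations satisfy 1.2(1) and (2). This is the main theorem of \cite{W5}, together with the stability proved in \cite{MW} and the twisted identity of \cite{W3}, see \cite{W4} 2.1. By 1.3, $\pi^{Lu}=\pi$ over that field.

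By (5) and 4.1(2), for $\varphi$ of good parity, $\pi^{Lu}(\varphi,\epsilon)$ and $\pi(\varphi,\epsilon)$ therefore have the same multiplicities over every field of characteristic $0$. By lemma 4.1 they are isomorphic. Finally, the analogue of 4.1(3) holds for $\pi(\varphi,\epsilon)$, because transfer commutes with induction. So $\pi^{Lu}(\varphi,\epsilon)=\pi(\varphi,\epsilon)$ for every unramified $\varphi$.

\subsection{Positive characteristic}

Let $F$ and $F_\nu$ be as in 1.4, with $\nu$ large. By 4.1(1) and proposition 1.4(i), $(\sigma_k)_\nu$ satisfies the hypotheses of 4.2(4). So it is the representation $\sigma_k$ over $F_\nu$. Hence $\pi\mapsto\pi_\nu$ preserves the multiplicities $\mu$.

By 4.1(2) and lemma 4.1, we get $\pi^{Lu}(\varphi,\epsilon)_\nu=\pi^{Lu}(\varphi_\nu,\epsilon)$ for $\varphi$ of good parity. By 4.1(3) and 1.4(i), the same holds for every unramified $\varphi$. By 4.2 and proposition 1.6,
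$$\pi^{Lu}(\varphi,\epsilon)_\nu=\pi(\varphi_\nu,\epsilon)=\pi(\varphi,\epsilon)_\nu.$$
So $\pi^{Lu}(\varphi,\epsilon)=\pi(\varphi,\epsilon)$. This completes the proof of theorem 1. $\square$

\bigskip

{\bf Index of notation}

$A^+$ 2.1; $B_j$ 2.1; $C_i$ 1.1; $d(R)$ 1.1; ${\bf D}(R)$ 1.1; $D(y)$ 2.1; $\Delta(R_2,x)$ 1.1; $e_j$ 2.1; $F_\nu$, $f_\nu$, $\varphi_\nu$ 1.4; $Jac_\xi$ 4.1; $K_m$ 1.4, 2.1; $l(y)$ 2.3; $\mu$ 4.1; $\pi_\nu$ 1.4; $R_x$ 1.1; $\sigma_k$ 4.1; $\Sigma_r$ 2.4; $T_y$ 2.3; $\tilde\tau_\varphi$ 1.2; $\Theta_\varphi$ 1.2; $\Theta_\pi^{st}$ 1.5.

\end{document}
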